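# A counterexample to the Casson invariant conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Neumann and Wahl conjectured in 1990 that if the link of an isolated complete intersection surface singularity is an integral homology sphere, then its Casson invariant is one eighth of the signature of the Milnor fibre. We give an explicit counterexample in $\mathbb C^4$. We also show that the error is unbounded, that one homology sphere can be the link of complete intersections with arbitrarily many different Milnor numbers, and that such links need not satisfy the semigroup condition.

## 1. Introduction

Throughout, ICIS means an isolated complete intersection singularity of dimension two, and homology spheres are integral. We write $p_g$ for the geometric genus, and $\mu$ and $\sigma$ for the second Betti number and the signature of the Milnor fibre. The Casson invariant is normalized by $\lambda(\Sigma(2,3,5))=-1$.

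**Casson invariant conjecture** [NW90]. *If the link $\Sigma$ of an ICIS is a homology sphere, then $\lambda(\Sigma)=\sigma/8$.*

### Previous results

Fintushel and Stern [FS] proved the formula for the Brieskorn spheres $\Sigma(p,q,r)$. Neumann and Wahl [NW90] proved it for weighted homogeneous singularities and for suspensions of plane curves. They later constructed the singularities of splice type [NW05a], and proved the formula for those whose nodes lie on a line [NW05b]. Némethi and Okuma [NO] proved it for all singularities of splice type. Cueto, Popescu-Pampu and Stepanov [CPS] have outlined a proof of the stronger Milnor fibre conjecture for this class.

Examples of Luengo, Melle-Hernández and Némethi [LMN] show that the analogous formula for $p_g$ fails for general Gorenstein singularities; see [NW05b]. For complete intersections the conjecture remained open. So did two related conjectures of Neumann and Wahl:

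- every ICIS with homology sphere link is of splice type;
- the splice diagram of such a link satisfies the semigroup condition [NW05b, Conjecture 1].

See the surveys [W] and [CPS]. We disprove all three conjectures.

### New results

In $\mathbb C[x,y,z,w]$ put

$$
\begin{aligned}
a&=5y-4wx+3w^4, & b&=5z+wy-3w^2x, & c&=x-2w^3,\\
d&=5x^2-4wz-2w^2y, & e&=y+2wx,\\
H&=35xy^2-23wz^2, & L&=35y^2(wy+2z)-23xz^2 .
\end{aligned}
$$

Define two germs at the origin of $\mathbb C^4$:

$$
X:\ \begin{cases} ad-b^2=9H,\\ ae^2-2bce+c^2d=12w^2H+4L+w^{15},\end{cases}
\qquad
X':\ \begin{cases} z^2-x^5=w^3y,\\ y^2=x^5z+w^{17}.\end{cases}
$$

**Theorem A.** *Both $X$ and $X'$ are ICIS. They have the same oriented link $\Sigma$. It is the homology sphere obtained by splicing $\Sigma(2,5,23)$ and $\Sigma(2,15,17)$ along the fibres of orders $23$ and $15$. Their invariants are:*

| | multiplicity | $p_g$ | $\mu$ | $\sigma/8$ | $\lambda(\Sigma)$ |
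|---|---|---|---|---|---|
| $X$ | 6 | 46 | 352 | −21 | −23 |
| $X'$ | 4 | 48 | 376 | −23 | −23 |

*Thus $X$ violates the Casson invariant conjecture and, by [NO], is not of splice type.*

**Theorem B.**

1. *For every positive $n$ prime to $30$ there is an ICIS in $\mathbb C^4$ with homology sphere link and $\sigma/8-\lambda=2n$.*
2. *There is an ICIS in $\mathbb C^5$ whose link is a homology sphere that violates the semigroup condition.*
3. *For every $k$ there is a homology sphere that is the link of $2^k$ ICIS with pairwise different Milnor numbers.*

Our examples are not hypersurfaces, and we do not decide the conjecture for hypersurfaces in $\mathbb C^3$.

### Method

We use the key idea of [NW05a]. One starts with a weighted homogeneous complete intersection with non-isolated singularities and adds terms of higher weight. The link is then read off from a weighted blow-up, on which a smaller splice-quotient singularity remains.

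Our leading forms, however, are not splice equations. They define a double structure on the determinantal surface

$$\operatorname{rank}\begin{pmatrix}a&b&c\\ b&d&e\end{pmatrix}\le1 .$$

It is classical that such a partly symmetric matrix defines a set-theoretic complete intersection; see Valla [V]. The blow-ups of $X$ and $X'$ turn out to have the same topology, while their exceptional divisors have different cohomology.

## 2. Tools

Suppose an ICIS has a good resolution whose graph $\Gamma$ is a tree of rational curves with $|\Gamma|$ vertices. The formulas of Laufer [La] and Durfee [D] give

$$
\mu=12p_g+K^2+|\Gamma|,\qquad \sigma=-8p_g-K^2-|\Gamma|, \tag{1}
$$

where $K$ is the canonical class of the resolution.

Now let $\Gamma$ be a negative definite tree of rational curves, with no $(-1)$-vertex and with all nodes trivalent. Determinants refer to the negative of the intersection form.

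The *splice weights* at a node $v$ are the determinants of the three branches at $v$, and $d_v$ is their product. To each leaf $l$ attach a variable $z_l$. Its *$v$-weight* is the product of the splice weights adjacent to, but not on, the path from $v$ to $l$.

Let $E_l^*$ be the rational cycle with $E_l^*\cdot E_j=-\delta_{lj}$. The discriminant group $D(\Gamma)$ has order $\det\Gamma$ and acts diagonally on the variables. The class of $-E_l^*$ multiplies $z_m$ by $\exp(2\pi i\,E_l^*\cdot E_m^*)$.

**Theorem NW** [NW05a, Theorem 7.2]. *Suppose that for each node $v$ we have an equation*

$$c_1M_1+c_2M_2+c_3M_3+(\text{terms of $v$-weight}>d_v)=0,\qquad c_i\in\mathbb C^*,$$

*where $M_i$ is a monomial of $v$-weight $d_v$ in the variables of the $i$-th branch. Suppose that all terms of this equation transform by one character of $D(\Gamma)$.*

*Then the equations define an ICIS. Its quotient by $D(\Gamma)$ is normal and has a good resolution with graph $\Gamma$. On the quotient, the zero set of $z_l^{\det\Gamma}$ is an irreducible curve, along which this function vanishes to order $\det\Gamma$. The strict transform of this curve is smooth and meets the exceptional divisor transversally, on $E_l$.*

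## 3. A local model

Let $\Gamma$ be the following graph, where $E_6^2=-3$, $C^2=-5$, and all other self-intersections are $-2$.

```
                    E12            E13
                    |              |
E1 - E2 - E3 - E4 - E5 - E6 - E7 - E8 - E9 - E10 - E11 - C
```

Let $\Gamma_0$ be $\Gamma$ with $C$ removed. We use four cycles on $\Gamma_0$, with the following coefficients.

| | $E_1$ | $E_2$ | $E_3$ | $E_4$ | $E_5$ | $E_6$ | $E_7$ | $E_8$ | $E_9$ | $E_{10}$ | $E_{11}$ | $E_{12}$ | $E_{13}$ |
|---|---|---|---|---|---|---|---|---|---|---|---|---|---|
| $D_x=E_1^*$ | 2 | 3 | 4 | 5 | 6 | 4 | 6 | 8 | 6 | 4 | 2 | 3 | 4 |
| $D_z=E_{12}^*$ | 3 | 6 | 9 | 12 | 15 | 10 | 15 | 20 | 15 | 10 | 5 | 8 | 10 |
| $D_\varepsilon=2E_{11}^*$ | 4 | 8 | 12 | 16 | 20 | 14 | 22 | 30 | 23 | 16 | 9 | 10 | 15 |
| $Z_0=E_6^*$ | 4 | 8 | 12 | 16 | 20 | 14 | 21 | 28 | 21 | 14 | 7 | 10 | 14 |

By adjunction, $-Z_0$ is the canonical cycle of $\Gamma_0$.

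Let $J_n\subset\mathbb C\{x,z,\varepsilon\}$ be the ideal generated by the monomials $x^iz^j$ with $2i+5j\ge n$.

**Proposition 1.** *Let $f,B,\eta\in\mathbb C\{x,z,\varepsilon\}$, where $\eta$ is a unit and*

$$f\in\kappa(z^2-x^5)+J_{11}+\varepsilon J_{10}\quad(\kappa\in\mathbb C^*),\qquad B\in J_{14}.$$

*Suppose there is an arc $(x,z,\varepsilon)=(t^2+\cdots,\ t^5+\cdots,\ 0)$ on which $f$ vanishes identically and $B$ has order $15$. Let*

$$S=\{f^2=\varepsilon B+\eta\varepsilon^3\}\subset(\mathbb C^3,0).$$

*Then $S$ is normal and has a good resolution with graph $\Gamma_0$. On it, $\operatorname{div}(\varepsilon)=D_\varepsilon+2C$, where $C$ is a smooth curve germ meeting the exceptional divisor transversally on $E_{11}$. Moreover, $p_g(S)=5$.*

*Proof.* Modulo $J_{16}+\varepsilon J_{14}$, the series $B$ is a linear combination of $x^7$, $x^2z^2$, $x^5z$ and $z^3$. Subtracting multiples of $x^2f$ and then of $zf$ gives

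$$B=(c_1x^2+c_2z)f+\alpha x^7+\beta x^5z+B_1,\qquad B_1\in J_{16}+\varepsilon J_{14},$$

with constants $c_1,c_2,\alpha,\beta$. Restricting to the arc shows that $\alpha=0$ and $\beta\ne0$.

Put $\varepsilon=\rho^2$ and consider, in the variables $x,z,\zeta,\rho$, the equations

$$
f=\rho\zeta,\qquad \zeta^2=\beta x^5z+\eta\rho^4+(c_1x^2+c_2z)\rho\zeta+B_1. \tag{2}
$$

We check that Theorem NW applies to $\Gamma_0$, with $x,z,\zeta,\rho$ attached to $E_1,E_{12},E_{13},E_{11}$.

The splice weights at $E_5$ are $5,2,6$, towards $E_1,E_{12},E_8$. At $E_8$ they are $15,2,4$, towards $E_5,E_{13},E_{11}$. The string between the nodes has determinant $5$. So by [NW05a, Proposition 12.3],

$$\det\Gamma_0=(6\cdot15-5\cdot2\cdot2\cdot4)/5=2.$$

The row $D_\varepsilon$ of the table shows that $E_{11}^*$ generates $D(\Gamma_0)$ and acts by

$$(x,z,\zeta,\rho)\mapsto(x,z,-\zeta,-\rho).$$

Every term of (2) is invariant under this action.

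At $E_5$ the weights of $(x,z,\zeta,\rho)$ are $(12,30,40,20)$, and $d_v=60$. The monomials $x^5,z^2,\rho\zeta$ have weight $60$. All other terms of the first equation have weight at least $66$.

At $E_8$ the weights are $(16,40,60,30)$, and $d_v=120$. The monomials $x^5z,\zeta^2,\rho^4$ have weight $120$. The terms $x^2\rho\zeta$, $z\rho\zeta$, $B_1$ and $(\eta-\eta(0))\rho^4$ have weight at least $122$.

So Theorem NW applies. The invariants of the involution are generated by $x,z,\varepsilon,\rho\zeta,\zeta^2$, with the single relation $(\rho\zeta)^2=\varepsilon\zeta^2$. The system (2) is equivalent to $\rho\zeta=f$ and $\zeta^2=B+\eta\varepsilon^2$. Hence the quotient is $S$. This proves the assertions about the resolution. It also shows that the exceptional parts of $\operatorname{div}(x)$ and $\operatorname{div}(z)$ are $D_x$ and $D_z$.

Since $S$ is Gorenstein, $p_g(S)$ is the colength of the ideal $I$ of functions whose divisor on the resolution is at least $Z_0$. The table shows that $\varepsilon,x^4,xz,z^2\in I$. So $1,x,x^2,z,x^3$ span $\mathcal O_S/I$. Their orders along $E_5$ are $0,6,12,15,18$, which are distinct and less than $20$. They are therefore independent modulo $I$, and $p_g(S)=5$. ∎

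## 4. The weighted blow-ups

Give $(x,y,z,w)$ the weights $(3,4,5,1)$ for $X$ and $(2,7,5,1)$ for $X'$. The weighted blow-up of $\mathbb C^4$ is

$$\big((\mathbb C^4\setminus0)\times\mathbb C\big)/\mathbb C^*,$$

where the last coordinate $\varepsilon$ has weight $-1$. The map $\pi$ to $\mathbb C^4$ multiplies a coordinate of weight $m$ by $\varepsilon^m$.

For $Y=X$ or $X'$, define $\widetilde Y$ by pulling back the two equations and dividing each by the largest possible power of $\varepsilon$. Let $R$ be the quotient of $\mathbb C[x,y,z,w]$ by the two leading forms, and put

$$Z=\widetilde Y\cap\{\varepsilon=0\}=\operatorname{Proj}R.$$

**Proposition 2.** *The following hold for both $X$ and $X'$.*

1. *The support of $Z$ is a curve $C$, parametrized bijectively by $(t:w)\in\mathbb P^1$. The coordinates $x,y,z$ are forms in $(t,w)$ whose degrees are their weights. The group $\mathbb C^*$ acts freely over $C$, and $C$ is smooth where $tw\neq0$.*
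2. *$\widetilde Y$ is smooth along $C$, except at the point $P=\{t=0\}$.*
3. *In the chart $w=1$, the germ $(\widetilde Y,P)$ with its function $\varepsilon$ has the form of Proposition 1.*

*Proof for $X'$.* The equations of the blow-up are

$$z^2-x^5=w^3y,\qquad y^2=\varepsilon x^5z+\varepsilon^3w^{17}.$$

The curve $C$ is $(x,y,z)=(t^2,0,t^5)$, and assertion 1 follows. For $t\ne0$, the Jacobian with respect to $(z,\varepsilon)$ is invertible along $C$. At $P$, eliminate $y$ and take $f=z^2-x^5$, $B=x^5z$ and $\eta=1$. ∎

*Proof for $X$.* Put

$$F=ad-b^2,\qquad G=ae^2-2bce+c^2d,\qquad h_1=9H,\qquad h_2=12w^2H+4L.$$

These are weighted homogeneous of degrees $10,12,11,13$. So $\widetilde X$ is given by

$$
F=\varepsilon h_1,\qquad G=\varepsilon h_2+\varepsilon^3w^{15}. \tag{3}
$$

**Step 1: identities.** Let $f=ae-bc$ and $g=be-cd$. Formally in $a,\dots,e$,

$$
aG=f^2+c^2F,\qquad d\cdot G=g^2+e^2F,\qquad ag=bf-cF. \tag{4}
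$$

Expanding in $x,y,z,w$ gives

$$
f=5\varphi_8,\qquad g=5\varphi_9-4w\varphi_8,\qquad F=25\varphi_{10}+20w\varphi_9-6w^2\varphi_8, \tag{5}
$$

where

$$
\begin{aligned}
\varphi_8&=y^2-xz+wxy-w^2x^2+2w^3z+w^4y,\\
\varphi_9&=yz-x^3+wy^2+2wxz+w^2xy,\\
\varphi_{10}&=x^2y-(z+wy)^2 .
\end{aligned}
$$

Consider the parametrization

$$
x=t^3+wt^2,\qquad y=t^4,\qquad z=t^5, \tag{6}
$$

and put

$$r=t-w,\qquad p=5t^2+6wt+3w^2,\qquad q=t^2+2wt+2w^2.$$

Substituting (6) gives

$$
a=pr^2,\quad b=prt^2,\quad d=pt^4,\quad c=qr,\quad e=qt^2. \tag{7}
$$

It also gives

$$h_1=t^{10}(315t+108w),\qquad h_2=t^{10}(188t^3+48wt^2+420w^2t+144w^3),$$

from which

$$
ph_2-q^2h_1=625\,t^{15}. \tag{8}
$$

**Step 2: the curve.** By (7), $F$ and $G$ vanish on (6). Conversely, suppose $F=G=0$. Then (4) and (5) give $\varphi_8=\varphi_9=\varphi_{10}=0$.

If $x\ne0$, put $\tau=(z+wy)/x$. Then $y=\tau^2$, $z=\tau(x-w\tau)$, and

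$$0=\varphi_9=x\big(\tau^3-(x-w\tau)^2\big).$$

So $\tau=t^2$ and $x-w\tau=t^3$ for some $t$, which is (6).

If $x=0$, then $z=-wy$ and $\varphi_8=y(y-w^4)$. This gives (6) with $t=0$ or $t=-w$.

In the chart $w=1$, the parametrization has inverse $t=z/y$ away from $t=0$. There is one point with $w=0$, and its stabilizer is trivial because $\gcd(3,4,5)=1$. This proves assertion 1.

**Step 3: smoothness.** Let $\nabla$ denote the gradient in $(x,y,z,w)$. By (7), at a point of (6) we have

$$\nabla F=p\,\theta,\qquad \nabla G=q^2\theta,\qquad\text{where}\quad\theta=t^4\nabla a-2rt^2\nabla b+r^2\nabla d .$$

Two components of $\theta$ are

$$\theta_y=5t^4-2wrt^2-2w^2r^2,\qquad \theta_z=-2r(5t^2+2wr).$$

If $\theta_z=0$, then $wr=0$ or $wr=-\tfrac52t^2$, and so $\theta_y=5t^4$ or $\theta_y=-\tfrac52t^4$. Thus $\theta\ne0$ when $t\ne0$.

Along $\varepsilon=0$, the Jacobian of (3) has rows $(p\theta,-h_1)$ and $(q^2\theta,-h_2)$. By (8) they are independent when $t\neq0$. This proves assertion 2.

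**Step 4: the point $P$.** Set $w=1$. Then $P$ is the origin of $(x,y,z,\varepsilon)$-space, and $a(P)=3$. The first equation of (3) reads

$$y\,(6-14x+11y+30z-25x^2+315\varepsilon xy)=6x^2-12z-20x^3+46xz-25z^2+207\varepsilon z^2 .$$

It determines $y\in\mathbb C\{x,z,\varepsilon\}$, and we use it to eliminate $y$ from now on. The bracket is a unit, so we obtain in turn

$$
y\in J_4,\qquad y+2z-x^2\in J_6,\qquad H\in J_{10}. \tag{9}
$$

By (4), the second equation of (3) becomes

$$f^2=\varepsilon B+a\varepsilon^3,\qquad\text{where}\quad B=ah_2-c^2h_1 .$$

We have $L=xH+35y^2(y+2z-x^2)$, and hence

$$B=5H(12y-5x^2+4xy)+140\,a\,y^2(y+2z-x^2).$$

So $B\in J_{14}$ by (9).

Next put

$$\psi=y\varphi_8+\varphi_{10}=xy^2-z^2-xyz+y^3.$$

By (9), $\psi\in x^5-z^2+J_{11}$. By (5), $25\psi=(5y-2)f-4g+F$. The last identity of (4) then gives

$$25a\psi=\big(a(5y-2)-4b\big)f+(a+4c)F .$$

Modulo $J_2$ we have $a\equiv3$ and $a(5y-2)-4b\equiv-6$. Also $F=9\varepsilon H\in\varepsilon J_{10}$. Therefore

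$$f\in\tfrac{25}{2}(z^2-x^5)+J_{11}+\varepsilon J_{10}.$$

Finally, take the arc (6) with $\varepsilon=0$. On it, (7) and (8) give $f=0$ and $B=625(t-1)^2t^{15}$. So the hypotheses of Proposition 1 hold with $\eta=a$. This proves assertion 3. ∎

## 5. Proof of Theorem A

Let $Y$ be $X$ or $X'$. The map $\pi$ is proper and is an isomorphism away from $C$. By Propositions 1 and 2, $\widetilde Y$ is a normal surface near $C$, with $P$ as its only singular point. Hence $Y$ is an ICIS.

### The link

Resolve $P$ as in Proposition 1, and keep the name $C$ for the strict transform. Let $W$ be the divisor of the homogeneous coordinate $w$ on $\widetilde Y$. It misses $P$, and $W\cdot C=1$ by Proposition 2(1). So $W$ and $C$ are smooth and transversal at their common point, and $C$ is a smooth rational curve.

The function $w$ on $Y$ pulls back to $\varepsilon w$, so its divisor on the resolution is

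$$
D_\varepsilon+2C+W. \tag{10}
$$

Intersecting with $C$ gives $9+2C^2+1=0$. Thus $C^2=-5$, and the resolution graph of $Y$ is $\Gamma$.

In particular, $X$ and $X'$ have the same oriented link $\Sigma$. In both, the curve $w=0$ is reduced and irreducible and cuts out the same knot.

On $\Gamma_0$ the coefficient of $E_{11}$ in $E_{11}^*$ is $9/2$. Hence

$$\det\Gamma=\det\Gamma_0\cdot(5-9/2)=1,$$

so $\Sigma$ is a homology sphere. The splice weights at $E_5$ are $5,2,23$, towards $E_1,E_{12},E_8$. At $E_8$ they are $15,2,17$, towards $E_5,E_{13},C$. By [EN], $\Sigma$ is the splice stated in the theorem.

### The geometric genus

Work over a small Stein representative of $Y$. The fibres of $\pi$ have dimension at most one, so the Leray spectral sequence gives

$$p_g(Y)=h^1(\widetilde Y,\mathcal O)+p_g(\widetilde Y,P)=h^1(\widetilde Y,\mathcal O)+5 .$$

The divisor $Z$ is Cartier, and $\mathcal O(-Z)|_Z=\mathcal O_Z(1)$ is ample. So $H^1(\widetilde Y,\mathcal O(-nZ))=0$ for large $n$.

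The ring $R$ is a two-dimensional graded complete intersection. Its canonical module is $R(9)$ in both cases, since

$$(10+12)-(3+4+5+1)=(10+14)-(2+7+5+1)=9.$$

Consequently $H^0(Z,\mathcal O_Z(n))=R_n$, and $H^1(Z,\mathcal O_Z(n))$ is dual to $R_{9-n}$.

Every element of $R_n$ lifts to $H^0(\widetilde Y,\mathcal O(-nZ))$, by pulling back a polynomial that represents it. So for each $n\ge0$ the sequence

$$0\to H^1(\mathcal O(-(n+1)Z))\to H^1(\mathcal O(-nZ))\to H^1(\mathcal O_Z(n))\to0$$

is exact. It follows that

$$h^1(\widetilde Y,\mathcal O)=\sum_{n=0}^9\dim R_n.$$

The ring $R$ has no relations in degree below $10$, so we only need to count monomials. A monomial in $x,y,z$ of weight $m\le9$ contributes $10-m$ to the sum, one for each possible power of $w$.

For $X$ the monomials are $1,x,y,z,x^2,xy,xz,y^2,x^3,yz$. They contribute

$$10+7+6+5+4+3+2+2+1+1=41.$$

For $X'$ they are $1,x,x^2,z,x^3,xz,y,x^4,x^2z,xy$. They contribute

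$$10+8+6+5+4+3+3+2+1+1=43.$$

Therefore $p_g(X)=46$ and $p_g(X')=48$.

### The remaining invariants

The cycle $Z_0+10(D_\varepsilon+2C)$ has intersection number $-1$ with $E_6$, $-3$ with $C$, and $0$ with the other exceptional curves. So it equals $-K$, and

$$K^2+|\Gamma|=-154-3\cdot20+14=-200.$$

By (1), $(\mu,\sigma)$ is $(352,-168)$ for $X$ and $(376,-184)$ for $X'$. Since the links agree, this already disproves the conjecture.

The Casson invariant is additive under splicing [BN]. The Brieskorn singularities with exponents $(2,5,23)$ and $(2,15,17)$ have $(\mu,p_g)=(88,8)$ and $(224,24)$. Their signatures $4p_g-\mu$ are $-56$ and $-128$. By [FS],

$$\lambda(\Sigma)=-7-16=-23.$$

This gives an independent check on the computation: $X'$ is of splice type, so [NO] requires $\sigma(X')=8\cdot(-23)=-184$, as we found.

In the ordinary grading, the initial forms of the equations of $X$ are $-25z^2$ and a cubic congruent to $5y^3$ modulo $z$. They are coprime, so $X$ has multiplicity $6$. The initial forms for $X'$ are $z^2$ and $y^2$, so $X'$ has multiplicity $4$. ∎

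## 6. Proof of Theorem B

We need a standard fact about cyclic covers. Let $h$ be a function on an ICIS with homology sphere link, and suppose that $h=0$ is reduced and irreducible. Mark its knot by an arrow in the splice diagram. At each node, call the weight on the edge towards the arrow *near*, and the other weights *far*.

**Lemma 3.** *If $n$ is prime to all far weights, then $\{v^n=h\}$ is an ICIS with homology sphere link. Its splice diagram, with an arrow for $v=0$, is obtained by multiplying every near weight by $n$.*

*Proof.* The singularity is isolated because $h=0$ is reduced. Its link is the $n$-fold cyclic cover branched along the knot.

Consider a splice component $\Sigma(a_1,\dots,a_j)$ with near weight $a_1$, and let $K_1$ be the corresponding fibre. On this piece, linking with the knot equals $m\operatorname{lk}(\cdot,K_1)$, where $m$ is a product of far weights [EN, §10]. Since $m$ is prime to $n$, the cover on this piece is the restriction of

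$$\Sigma(na_1,a_2,\dots,a_j)\to\Sigma(a_1,\dots,a_j).$$

Meridians lift to meridians and longitudes to longitudes, as one sees by lifting meridian discs and Seifert surfaces. So the lifted pieces are again glued by splicing. ∎

### Proof of part 1

For $Y=X$ or $X'$, let $Y_n$ be obtained by substituting $w^n$ for $w$. The far weights for the knot $w=0$ are $5,2,15,2$. By Lemma 3, if $n$ is prime to $30$, then $X_n$ and $X'_n$ have the same homology sphere link, with the same knot $w=0$. Its splice weights are $(5,2,23n)$ and $(15,2,17n)$.

A'Campo's formula applied to (10) gives

$$1-\mu(W)=4+10+15-20-30$$

for the curve $W=\{w=0\}\subset Y$. So $\mu(W)=22$ in both cases.

By the Lê–Greuel formula [Lo, Chapter 5], $\mu(Y)+\mu(W)$ is the colength in $\mathcal O_Y$ of the ideal of maximal minors of the Jacobian with respect to $x,y,z$. The substitution multiplies this colength by $n$. Hence

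$$
\mu(X_n)=374n-22,\qquad \mu(X'_n)=398n-22. \tag{11}
$$

By (1), $\sigma(X_n)=\sigma(X'_n)+16n$. The germ $X'_n$ is of splice type, so $\sigma(X'_n)=8\lambda$ by [NO]. Thus $\sigma(X_n)/8-\lambda=2n$. ∎

### Proof of part 2

On $X$ take $h=f-w^8$, with $f=ae-bc$ as before. Its pullback to $\widetilde X$ is $\varepsilon^8(f-w^8)$. Since $f$ vanishes on $C$, the strict transform of $h=0$ meets $C$ only where $w=0$.

Near that point, (3) and (4) give

$$f^2=\varepsilon\,(ah_2-c^2h_1+\varepsilon^2aw^{15}).$$

The bracket is a unit by (7) and (8), and $\varepsilon$ vanishes to order two along $C$. So $f$ is a local equation of $C$, and $(f,w)$ are local coordinates. The strict transform is the smooth curve $f=w^8$. In particular, $h=0$ is reduced and irreducible.

Eight blow-ups give an embedded resolution. Afterwards $C^2=-13$, and $C$ meets a new $(-1)$-curve that carries the arrow and a string of seven $(-2)$-curves. The weights at this new node are $2(13-9/2)=17$ towards $C$, $8$ on the string, and $1$ on the arrow.

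By Lemma 3, $\{v^7=h\}\subset X\times\mathbb C$ is an ICIS in $\mathbb C^5$. Its link is the homology sphere with the following splice diagram.

```
         o                  o                  o
         |                  |                  |
         |2                 |2                 |8
o-----5--*--161--------15---*--119--------17---*--7-----o
```

At the right-hand node, the semigroup condition [NW05a, §2] requires $17$ to lie in the semigroup generated by $2\cdot2$, $2\cdot5$ and $15$. But $17\notin\langle4,10,15\rangle$. ∎

### Proof of part 3

We may assume $k\ge3$. Fix distinct primes $m_1,\dots,m_k>30$, and put $M=\prod m_i$ and $M_i=M/m_i$.

The functions $x,y,z,f$ have orders $6,8,10,17$ on the curve $W\subset X$. The functions $x,z,y$ have orders $4,10,15$ on $W\subset X'$. So on each of $X$ and $X'$ we can fix a function $\gamma_i$ of order $m_i$ on $W$.

The map $(w,\gamma_i)$ to $\mathbb C^2$ is finite of degree $m_i$, and its branch curve meets $w=0$ only at the origin. Choose $n$ prime to $30$ and so large that, after substituting $w=v^n$, all these branch curves have tangent cone supported on $\gamma_i=0$.

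For each of the $2^k$ choices of $Y^1,\dots,Y^k\in\{X,X'\}$, define

$$V=\{\,w_i=v^n,\ \ \gamma_i=u-iv\ \ (i=1,\dots,k)\,\}\subset\mathbb C^2_{u,v}\times Y^1\times\dots\times Y^k .$$

Here $i$ is the integer index and $w_i$ is the function $w$ on $Y^i$. The germ $V$ is the fibre product over $\mathbb C^2$ of the germs $Y^i_n$, and it is a two-dimensional complete intersection. Over each point other than the origin, at most one factor is branched. So $V$ is an ICIS.

**The link of $V$.** Realize the link over the boundary of the small bidisc $|v|\le\delta$, $|u|\le(k+1)\delta$. The $i$-th factor is branched only inside the solid torus

$$T_i=\{|v|=\delta,\ |u-iv|\le\delta/3\}.$$

Over the complementary solid torus it is the cyclic cover of degree $m_i$, because the core $v=0$ has connected preimage. Hence over the complement of $\bigcup T_i$ we obtain the exterior of the $k$ singular fibres of $\Sigma(m_1,\dots,m_k)$, which is the link of $\{z_i^{m_i}=u-iv\}$.

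Over $T_i$, the other factors together extract an $M_i$-th root of $v$. So there we obtain the exterior of the knot $w=0$ in the link of $Y^i_{nM_i}$.

Over $\partial T_i$, the curves $v=\text{const}$ are longitudes of this knot and meridians of the $i$-th singular fibre. The curves $u-iv=\text{const}$ play the opposite roles. So the gluing is a splicing. By the proof of part 1, the link of $V$ is therefore a homology sphere that does not depend on the choice of the $Y^i$.

**The Milnor number of $V$.** Smooth each $Y^i_n$. Its Milnor fibre $\Phi_i$ is an $m_i$-sheeted branched cover of the bidisc. Translate these covering maps by small generic vectors, so that their branch curves meet transversally, at general points, and with no triple points. The fibre product $\Phi$ is then smooth and is the Milnor fibre of $V$.

Write $m_i-\nu_i$ for the function on the bidisc that counts preimages in $\Phi_i$. Integrating with respect to Euler characteristic gives

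$$\int\nu_i\,d\chi=m_i-\chi(\Phi_i).$$

For $i\neq j$, the integral $\int\nu_i\nu_j\,d\chi$ is the intersection number of the two discriminant divisors. Before smoothing, these divisors have distinct tangent lines, both transversal to $v=0$. By Riemann–Hurwitz on the Milnor fibre of $W$, the $i$-th divisor has multiplicity $m_i+\mu(W)-1=m_i+21$. Products of three different $\nu_i$ vanish. Therefore

$$
\chi(\Phi)=\int\prod_i(m_i-\nu_i)\,d\chi
=M-\sum_iM_i\big(m_i-\chi(\Phi_i)\big)+\sum_{i<j}\frac{M}{m_im_j}(m_i+21)(m_j+21).
$$

By (11),

$$\mu(V)=\text{const}-24n\sum_{i:\,Y^i=X}M_i .$$

The last sum is nonzero modulo $m_i$ exactly when $Y^i=X$. So the $2^k$ Milnor numbers are distinct. ∎
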